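\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\Gc}{\Gamma_{\mathrm c}}
\newcommand{\Gw}{\Gamma_{\mathrm w}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}

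\title{Sharp exact controllability of incompressible ideal magnetohydrodynamics in general domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which states of incompressible ideal magnetohydrodynamics (MHD) can be joined by localized controls. The container is smooth and bounded, of any dimension $d\ge2$ and any topology, and the control zone touches each boundary component. Two states can then be joined, in any prescribed time, if and only if their magnetic fields share finitely many conserved fluxes. These fluxes need not vanish, and the assumption on the control zone cannot be weakened. A corresponding theorem for boundary controls is proved without assuming that the data extend to a larger domain. This answers questions of Rissel and of Kukavica, Novack, and Vicol. The proof combines Coron's return method with a two-stage damping of a linear system with frozen coefficients, and it does not pass through the state of rest.
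\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The subject of this article is the global exact controllability of an inviscid, perfectly conducting, incompressible fluid. The fluid fills a container $\D$ with outward unit normal $n$. Its velocity $u$, magnetic field $B$, and total pressure $p$ satisfy
\begin{equation}\label{eq:mhd}
\begin{gathered}
\partial_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p=\xi,\\
\partial_tB+u\cdot\nabla B-B\cdot\nabla u=\eta,\\
\dv u=\dv B=0\ \text{ in }\D,\qquad u\cdot n=B\cdot n=0\ \text{ on }\partial\D.
\end{gathered}
\end{equation}
The controls $\xi$ and $\eta$ are supported in a nonempty relatively open set $\omega\subset\D$. We ask when they can lead from a given state $(u_0,B_0)$ to a given state $(u_T,B_T)$ in time $T$.

Rissel \cite{R} showed that this is possible if $\D$ is planar and doubly connected, $\omega$ contains a cut of $\D$, and the harmonic parts of $B_0$ and $B_T$ vanish. He left four questions open \cite[Section~1.3]{R}: general planar domains, three dimensions, the optimal assumption on $\omega$, and equal but nonzero harmonic parts. For a channel with boundary controls, the last question had been posed by Kukavica, Novack, and Vicol \cite{KNV}. We answer all of them by giving necessary and sufficient conditions.

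\paragraph{Notations.}
Throughout, $\D$ is a compact, connected, oriented, smooth Riemannian manifold of dimension $d\ge2$ with smooth, possibly empty, boundary. The main example is the closure of a smoothly bounded domain in $\R^2$ or $\R^3$. We admit manifolds because they are needed for the boundary control of Euclidean domains. The symbol $z\cdot\nabla f$ denotes the covariant derivative, and $[z,f]=z\cdot\nabla f-f\cdot\nabla z$. Vector fields are identified with $1$-forms, and $f$ is called curl-free if $\dd f=0$.

We fix an integer $m$ and one of the two scales
\[
E^k=C^{k,\alpha}\ \text{ with }0<\alpha<1,\ m\ge1,
\qquad\text{or}\qquad
E^k=H^k\ \text{ with }m>1+d/2 .
\]
The norm of $E^k$ is $\|\cdot\|_k$, and $\langle\cdot,\cdot\rangle$ is the $L^2$ product. The divergence-free fields in $E^k$ that are tangential at $\partial\D$ form the space $E^k_*$. For a compact interval $I$, we set
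\[
\E^k(I)=\Big\{f\in C^0(I;C^0)\ :\ \|f\|_{k,I}:=\sup_{t\in I}\|f(t)\|_k<\infty\Big\}.
\]
By compact embedding, $\E^m(I)\subset C^0(I;E^{m-1}\cap C^1)$. The harmonic fields
\[
Z(\D)=\{Q\in C^\infty\ :\ \dd Q=0,\ \dv Q=0,\ Q\cdot n=0\text{ on }\partial\D\}
\]
form a finite-dimensional space, which represents the first cohomology of $\D$.

\subsection{Interior controllability}

A \emph{controlled trajectory} on $[0,T]$ is a solution of \eqref{eq:mhd} with
\[
u,B,\nabla p,\xi,\eta\in\E^m([0,T]),\qquad \supp\xi\cup\supp\eta\subset[0,T]\times\omega .
\]
The condition on the states is
\begin{equation}\label{eq:flux}
\langle B_T-B_0,Q\rangle=0\quad\text{for every }Q\in Z(\D)\text{ whose restriction to }\omega\text{ is a gradient.}
\end{equation}

\begin{example}
If the components of $\omega$ are simply connected, then \eqref{eq:flux} says that $B_0$ and $B_T$ have the same projection to $Z(\D)$. This applies to a sector of an annulus, and to a union of tiny half-balls, one at each boundary component. If the loops in $\omega$ span the first real homology of $\D$, for instance if $\D$ is simply connected, then \eqref{eq:flux} always holds.
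\end{example}

\begin{theorem}[Main result I]\label{thm:interior}
\leavevmode
\begin{enumerate}
\item[(i)] Suppose that $\omega$ meets every connected component of $\partial\D$. Let $T>0$ and $u_0,B_0,u_T,B_T\in E^m_*$. A controlled trajectory on $[0,T]$ with
\[
(u,B)(0)=(u_0,B_0),\qquad (u,B)(T)=(u_T,B_T)
\]
exists if and only if \eqref{eq:flux} holds.
\item[(ii)] Suppose that $\omega$ misses a component of $\partial\D$. Then there is a smooth $B_T\in E^m_*$, orthogonal to $Z(\D)$, such that no controlled trajectory leads from $(0,0)$ to $(0,B_T)$, whatever the time.
\end{enumerate}
\end{theorem}

\begin{remark}
Theorem~\ref{thm:interior} contains \cite[Theorem~1.2]{R} and solves \cite[Problems~1.4 and~1.5]{R}. It also improves the regularity. In \cite{R} one has $m\ge2$, and the controls are bounded in $C^{m-1,\alpha}$. Here $m=1$ is allowed, and the controls are bounded in $C^{m,\alpha}$ and continuous in time. In the Sobolev scale, the fields $u$ and $B$ in both main theorems belong to $C^0([0,T];H^m)$, by fact (F3) below applied to $u\pm B$.
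\end{remark}

\subsection{Boundary controllability}

Let $\Omega\subset\R^d$ be a bounded domain whose boundary consists of a controlled part $\Gc$ and a wall $\Gw$.

\subsubsection{Result}

\begin{assumption}\label{ass}
The sets $\Gc$ and $\Gw$ are compact smooth hypersurfaces that intersect exactly in their common, possibly empty, boundary. The set $\Gc$ meets every component of $\partial\Omega$. Moreover, one of the following holds.
\begin{enumerate}
\item[(A)] Near each point of $\Gc\cap\Gw$, a diffeomorphism maps $\Omega$ to the wedge $\{x_1>0,\,x_2>0\}$ and maps $\Gc$, $\Gw$ to its two faces. Elsewhere, $\Omega$ is smoothly bounded.
\item[(B)] $\Omega$ is smoothly bounded.
\end{enumerate}
\end{assumption}

Ducts and pipes belong to case (A). Case (B) is the geometry of the theorems of Coron and Glass for perfect fluids. We call a field \emph{admissible} if it is of class $E^m$ on $\overline\Omega$, divergence-free, and tangential at $\Gw$. In case (B) we require it to be tangential on a neighborhood of $\Gw$ in $\partial\Omega$. The system is
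\begin{equation}\label{eq:mhdb}
\begin{gathered}
\partial_tu+u\cdot\nabla u-B\cdot\nabla B+\nabla p=0,\qquad
\partial_tB+[u,B]=0\quad\text{in }\Omega,\\
\dv u=\dv B=0\ \text{ in }\Omega,\qquad u\cdot n=B\cdot n=0\ \text{ on }\Gw .
\end{gathered}
\end{equation}
As in \cite{Coron,Glass,KNV,R}, nothing is prescribed on $\Gc$, and the controls are read off from the traces of a solution. By a solution we mean $u,B\in\E^m([0,T])$ with $\nabla p$ piecewise (in time) of class $\E^m$.

\begin{theorem}[Main result II]\label{thm:boundary}
Under Assumption~\ref{ass}, let $T>0$ and let $u_0,B_0,u_T,B_T$ be admissible. A solution of \eqref{eq:mhdb} that leads from $(u_0,B_0)$ to $(u_T,B_T)$ in time $T$ exists if and only if
\begin{equation}\label{eq:fluxb}
\int_\Omega(B_T-B_0)\cdot Q\,\dd x=0
\end{equation}
for every smooth curl-free field $Q$ on $\overline\Omega$ whose tangential part vanishes on $\Gc$.
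\end{theorem}

\subsubsection{Examples}

\begin{example}
Let $\Omega=(0,1)^2$ and $\Gc=\{0,1\}\times[0,1]$. The test fields are $Q=ce_1+\nabla q$ with $q=0$ on $\Gc$. Hence \eqref{eq:fluxb} reduces to
\[
\int_\Omega B_0\cdot e_1\,\dd x=\int_\Omega B_T\cdot e_1\,\dd x .
\]
In \cite{KNV}, controllability is proved when both integrals vanish, and it is asked whether their equality suffices. Theorem~\ref{thm:boundary} shows that it does.
\end{example}

\begin{example}
Let $\Omega$ be smoothly bounded, and let $\Gc$ consist of one small disc in each component of $\partial\Omega$. For states that are tangential on all of $\partial\Omega$, condition \eqref{eq:fluxb} says that $B_0$ and $B_T$ have the same projection to $Z(\overline\Omega)$. In a solid torus, the toroidal magnetic flux is thus the only obstruction.
\end{example}

\subsection{Past, present, and future}

For the Euler equations, Coron \cite{Coron} in two dimensions and Glass \cite{Glass} in three dimensions proved by the return method that exact controllability holds when the controls reach every boundary component. The study of ideal MHD began with Rissel and Wang \cite{RW}, who considered a planar duct and needed an additional bulk force in the induction equation. Kukavica, Novack, and Vicol \cite{KNV} removed this force for states of zero flux. Rissel \cite{R} obtained the interior result recalled above, and deduced boundary controllability of simply connected planar domains for suitably extendable data. Kukavica and O\.za\'nski \cite{KO} treated boundary controls in two and three dimensions, for Sobolev states that extend as divergence-free tangential fields to a larger domain. Their boundaries may be less regular than ours. Approximate controllability on the torus by degenerate forces is studied in \cite{DRX}.

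The constructions without bulk forces in \cite{KNV,R,KO} erase the magnetic field, bring the fluid to rest, and then reverse time. This route is available only when the conserved fluxes vanish. Otherwise a magnetic field persists outside the control zone, and the coupled system has to be steered exactly. Treating the coupling as a source term loses a derivative. The Elsasser variables $u\pm B$ avoid this loss, but they do not by themselves give a control $\eta$ that is both localized and divergence-free.

We freeze the coefficients of the quadratic terms, in a way that keeps the system symmetric and conserves the fluxes. If the frozen coefficients have size $\varepsilon$, we reduce any flux-free state by a factor $O(\varepsilon)$ \emph{in the top norm} (Theorem~\ref{thm:damping}). This takes two stages. The first leaves a small remainder plus a remainder with one extra derivative. The second removes the smoother remainder by an explicit control for the decoupled system, and the extra derivative pays for the loss. A fixed point argument then gives exact controllability of the nonlinear system.

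Several ingredients are borrowed. The flushing flow is that of \cite{Coron,Glass}, and we include a short construction adapted to our setting. Controls obtained by cutting off transported quantities appear in \cite[Appendix]{CMS}, and cutoffs of magnetic potentials in \cite{R,DRX}. Writing the velocity as the projection of a transported $1$-form is the impulse formulation of \cite{Kuzmin,Oseledets}. The passage from damping to exact control for a reversible system is Russell's principle \cite{Russell}; see \cite{Zhang} for perturbation arguments in quasilinear control problems. Controlling singularities first and a compact remainder afterwards is familiar from wave equations \cite{BLR}.

Three points are not settled here. For smooth states we obtain trajectories of any prescribed finite regularity, but we do not claim a $C^\infty$ trajectory. In case (B) we do not treat normal traces whose support reaches the edge of $\Gc$. Finally, we do not describe the reachable set when $\omega$ misses a boundary component.

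\subsection{Organization}

Section~\ref{sec:global} reduces the sufficiency part of Theorem~\ref{thm:interior} to small states. Section~\ref{sec:local} proves the necessity statements and the result for small states. Theorem~\ref{thm:boundary} is deduced in Section~\ref{sec:boundary}.

\section{Local implies global}\label{sec:global}

Since the state of rest may be unreachable, the local result has to allow a general target.

\begin{theorem}\label{thm:local}
Suppose that $\omega$ meets every component of $\partial\D$. There is $\delta>0$ with the following property. If $u_0,B_0,u_T,B_T\in E^m_*$ satisfy \eqref{eq:flux} and
\[
\|u_0\|_m+\|B_0\|_m+\|u_T\|_m+\|B_T\|_m\le\delta,
\]
then a controlled trajectory on $[0,2]$ leads from $(u_0,B_0)$ to $(u_T,B_T)$, and its controls vanish near $t=0$ and $t=2$.
\end{theorem}

This implies the sufficiency in Theorem~\ref{thm:interior}(i). Given $T$ and arbitrary states with \eqref{eq:flux}, choose $J\in\mathbb N$ so large that $\lambda=T/(2J)$ satisfies
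\[
2\lambda\big(\|u_0\|_m+\|B_0\|_m+\|u_T\|_m+\|B_T\|_m\big)\le\delta .
\]
Theorem~\ref{thm:local} joins $\lambda(u_0,B_0)$ to $\lambda(u_T,B_T)$. It also joins $\lambda(u_0,B_0)$ to itself. The scaling
\[
(u,B)\mapsto\lambda^{-1}(u,B)(t/\lambda),\qquad (p,\xi,\eta)\mapsto\lambda^{-2}(p,\xi,\eta)(t/\lambda)
\]
preserves \eqref{eq:mhd}. It produces a trajectory from $(u_0,B_0)$ to $(u_T,B_T)$ and a loop at $(u_0,B_0)$, each of duration $T/J$. We run through the loop $J-1$ times and then follow the first trajectory. The controls vanish near the junctions. The field $\nabla p$ is continuous there, since it is the gradient part of $\xi-u\cdot\nabla u+B\cdot\nabla B$.

\section{Exact controllability of small solutions}\label{sec:local}

Section~\ref{sec:setup} collects the tools and the obstructions, and Section~\ref{sec:convection} constructs the flushing flow. In Section~\ref{sec:conclusion}, Theorem~\ref{thm:local} is derived from two linear results, whose proofs follow in Sections~\ref{sec:wp} and~\ref{sec:damping}.

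\subsection{Setup}\label{sec:setup}

We write $\iota$ for contraction and $\Lie$ for the Lie derivative of forms. For a $(d-2)$-form $A$, the vector field $\curl A$ is defined by $\iota_{\curl A}\vol=\dd A$. We call $A$ \emph{normal} if its pullback to $\partial\D$ vanishes. For $d=2$, a normal form is a stream function with zero boundary values. For $d=3$, it is a vector potential with $A\times n=0$.

If $z$ and $f$ are divergence-free, Cartan's formula gives
\begin{equation}\label{eq:cartan}
[z,\curl A]=\curl\Lie_zA,\qquad [z,f]=\curl(\iota_z\iota_f\vol).
\end{equation}
For any $z$ and $f$, with $f$ viewed as a $1$-form,
\begin{equation}\label{eq:lie}
\Lie_zf=z\cdot\nabla f+(\nabla z)^\top f,\qquad f\cdot\nabla z=(\nabla z)^\top f+\iota_f\dd z,
\end{equation}
where $(\nabla z)^\top f$ is the $1$-form $X\mapsto f\cdot(X\cdot\nabla z)$.

We use three classical facts.
\begin{enumerate}
\item[(F1)] \emph{Hodge--Morrey decomposition} (\cite[Chapter~7]{Morrey}, \cite[Chapter~2]{Schwarz}, \cite[Chapter~6]{CDK}). Every vector field $f\in L^2$ splits orthogonally as
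\[
f=\sG f+\sP_0f+\sH f,\qquad \sG f=\nabla q,\quad \sP_0f=\curl\sA f,
\]
where $\sG$ and $\sH$ are the orthogonal projections onto $\nabla H^1$ and $Z(\D)$, and $\sA f$ is normal. The maps $f\mapsto q$ and $f\mapsto\sA f$ can be chosen linear, bounded from $L^2$ to $H^1$, and bounded from $E^k$ to $E^{k+1}$ for $k\ge1$. The Leray projection is $\sP=\sP_0+\sH$.

\item[(F2)] \emph{Neumann problem} \cite{ADN}. If $\Delta\pi=F$ in $\D$ and $\partial_n\pi=g$ on $\partial\D$ in the weak sense, with $F\in E^{m-1}$ and $g\in E^m$, then $\|\nabla\pi\|_m\le C(\|F\|_{m-1}+\|g\|_m)$. If instead $g=0$ and $F\in L^\ell$ with $1<\ell<\infty$, then $\|\nabla\pi\|_{W^{1,\ell}}\le C\|F\|_{L^\ell}$.

\item[(F3)] \emph{Transport} (method of characteristics; see \cite{BF,BB}). Let $k\ge m$, let $z\in\E^k(I)$ be tangential at $\partial\D$, and let $s\in I$. For tensor fields $f_s\in E^k$ and $F\in\E^k(I)$, the problem $\partial_tf+z\cdot\nabla f=F$, $f(s)=f_s$, has a unique solution $f\in\E^k(I)$, and
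\[
\|f(t)\|_k\le C\Big(\|f_s\|_k+\Big|\int_s^t\|F(t')\|_k\,\dd t'\Big|\Big).
\]
The constant depends on $z$ and $I$ only through a bound for $\int_I\|z\|_k\,\dd t$. In the Sobolev scale, $f\in C^0(I;H^k)$.
\end{enumerate}

For $k\ge m$, we write $f_j\rightsquigarrow f$ in $\E^k(I)$, or in $E^k$, if the sequence is bounded in that space and converges uniformly. Closed balls are stable under this convergence. Since $E^k$ embeds compactly in $C^1$, uniform convergence may be replaced here by convergence in $C^0(I;L^2)$, or in $C^0(I;C^1)$. Consequently, a linear operator that is bounded on $L^2$ and from $E^k$ to $E^l$, where $k,l\ge m$, maps $\E^k(I)$ to $\E^l(I)$ and respects $\rightsquigarrow$.

For operators, square brackets denote commutators. If $\kappa$ is a smooth function, then $[\curl,\kappa]$ is multiplication by a smooth tensor.

\begin{lemma}\label{lem:calculus}
Let $z,f\in E^m_*$, and let $\kappa$ be a smooth function.
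\begin{enumerate}
\item[(a)] If $A\in C^1$ is normal, then $\sP_0\curl A=\curl A$. Moreover, $\sP_0[z,f]=[z,f]$.
\item[(b)] $\|\sG(z\cdot\nabla f)\|_m\le C\|z\|_m\|f\|_m$.
\item[(c)] The commutator $[\sG,\kappa]=-[\sP,\kappa]$ is bounded from $E^m$ to $E^{m+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For smooth curl-free $Q$, Stokes' theorem gives
\begin{equation}\label{eq:stokes}
\langle\curl A,Q\rangle=\int_\D Q\wedge\dd A=-\int_{\partial\D}Q\wedge A .
\end{equation}
This vanishes for normal $A$, so $\curl A$ is orthogonal to the gradients and to $Z(\D)$. The form $\iota_z\iota_f\vol$ is normal, because any $d$ vectors tangent to $\partial\D$ are linearly dependent. Now use \eqref{eq:cartan}.

(b) Extend $n$ smoothly to $\D$. Since $z$ and $f$ are divergence-free and tangential, $\sG(z\cdot\nabla f)=\nabla\pi$ with
\[
\Delta\pi=\operatorname{tr}(\nabla z\,\nabla f)+\operatorname{Ric}(z,f),\qquad \partial_n\pi=-f\cdot(z\cdot\nabla n).
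\]
For $C^1$ fields this holds weakly, by approximation. As $E^{m-1}$ and $E^m$ are algebras, (F2) gives the claim.

(c) Let $g\in E^m$ be any vector field, and write $\sG g=\nabla q$. From $\kappa\nabla q=\nabla(\kappa q)-q\nabla\kappa$ we get $[\sG,\kappa]g=\sG(\kappa\sP g)+\sP(q\nabla\kappa)$. By (a), $\sG\curl(\kappa\sA g)=0$. Hence
\[
[\sG,\kappa]g=\sG\big(\kappa\sH g-[\curl,\kappa]\sA g\big)+\sP(q\nabla\kappa).
\]
By (F1), the $E^{m+1}$ norms of $\sH g$, $\sA g$, and $q$ are at most $C\|g\|_m$.
\end{proof}

\paragraph{Conservation of fluxes.}
Consider a controlled trajectory. By Lemma~\ref{lem:calculus}(a), the control $\eta=\partial_tB+[u,B]$ is orthogonal to all gradients. Let $Q\in Z(\D)$ satisfy $Q=\nabla q$ in $\omega$. Choose a smooth $\chi$, compactly supported in $\omega$ and equal to $1$ near $\bigcup_t\supp\eta(t)$. Then
\[
\frac{\dd}{\dd t}\langle B,Q\rangle=\langle\eta,Q\rangle=\langle\eta,\nabla(\chi q)\rangle=0 .
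\]
Thus \eqref{eq:flux} is necessary.

\paragraph{An uncontrolled boundary component.}
Let $\Gamma$ be a component of $\partial\D$ that is disjoint from $\omega$. Particle paths starting on $\Gamma$ stay on $\Gamma$. Along them, $B$ solves the linear homogeneous equation $(\partial_t+u\cdot\nabla)B=B\cdot\nabla u$. Hence $B_0=0$ forces $B=0$ on $\Gamma$ at all times.

Take a smooth $(d-2)$-form $A_\Gamma\not\equiv0$ on $\Gamma$. In a collar of $\Gamma$ with normal coordinate $s$, set $B_T=\curl(s\chi(s)A_\Gamma)$, where $\chi$ is a cutoff with $\chi(0)=1$. This field does not vanish identically on $\Gamma$. By Lemma~\ref{lem:calculus}(a), it lies in $E^m_*$ and is orthogonal to $Z(\D)$. This proves Theorem~\ref{thm:interior}(ii).

\subsection{Convection strategy}\label{sec:convection}

For the rest of Section~\ref{sec:local}, $\omega$ meets every component of $\partial\D$. We express the flushing property through a function $\kappa$ that drops from $1$ to $0$ along each particle path and changes only while the particle is in $\omega$.

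\begin{lemma}\label{lem:flush}
There are smooth $y$, $p^*$, $\xi^*$, and $\kappa$ on $[0,1]\times\D$ with the following properties.
\begin{itemize}
\item The field $y$ is divergence-free and tangential, vanishes near $t=0$ and $t=1$, and satisfies $\partial_ty+y\cdot\nabla y+\nabla p^*=\xi^*$.
\item $\kappa(0,\cdot)=1$ and $\kappa(1,\cdot)=0$.
\item $\xi^*$, $\dd y$, and $\sigma:=\partial_t\kappa+y\cdot\nabla\kappa$ have compact support in $(0,1)\times\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\D^\circ=\D\setminus\partial\D$. Fix a small open ball $U\subset\omega\cap\D^\circ$, and let $Y$ be the space of all $\sP f$, where $f$ is a smooth vector field with compact support in $U$. Let $S$ denote either $\D^\circ$ or a component of $\partial\D$.

\emph{Step 1. If $x\in S\setminus\omega$, the values at $x$ of the fields in $Y$ fill $T_xS$.}
Suppose that $e\in T_xS$ is orthogonal to all these values. Fix $\ell\in(d,\infty)$. For $F\in L^\ell$, let $\pi_F$ solve the homogeneous Neumann problem with right-hand side $F$ minus its mean. By (F2), the functional $F\mapsto e\cdot\nabla\pi_F(x)$ is bounded on $L^\ell$. It is therefore represented by a function $K\in L^{\ell'}$. In particular,
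\begin{equation}\label{eq:green}
\int_\D K\Delta\psi=e\cdot\nabla\psi(x)\qquad\text{for smooth $\psi$ with }\partial_n\psi=0 .
\end{equation}
So $K$ is harmonic in the connected open set $\D^\circ\setminus\{x\}$. For $f$ supported in $U$, we have $\sP f=f-\nabla\pi_{\dv f}$ and $f(x)=0$. Thus $\int K\dv f=0$, which means that $K$ is constant in $U$. By unique continuation \cite{Aronszajn}, $K$ is constant almost everywhere, and the left-hand side of \eqref{eq:green} vanishes. Since $e\in T_xS$, there is a smooth $\psi$ with $\partial_n\psi=0$ and $\nabla\psi(x)=e$. Hence $e=0$.

\emph{Step 2. Every point can be moved into $\omega$.}
The flows of the fields in $Y$ generate a group of diffeomorphisms that preserve $S$. Let $S_0$ be the set of points of $S$ whose orbit avoids $\omega$. It is closed in $S$, because $\omega$ is open. If $x\in S_0$, then by Step 1 and the inverse function theorem the orbit of $x$ contains a neighborhood of $x$ in $S$. So $S_0$ is also open. Since $S$ is connected and meets $\omega$, the set $S_0$ is empty.

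By compactness, there are elements $\Phi_1,\dots,\Phi_L$ of the group and a smooth $\chi\ge0$, compactly supported in $\omega$, such that $\sum_l\chi\circ\Phi_l>0$ on $\D$.

\emph{Step 3. The profiles.}
Each of the maps $\Phi_1,\Phi_2\circ\Phi_1^{-1},\dots,\Phi_L\circ\Phi_{L-1}^{-1}$ is a finite composition of flows of fields $\sP f_j\in Y$. We run these flows one after another. That is, we put $y=\sP f$ with $f=\sum_j\lambda_j(t)f_j$, for suitable $\lambda_j\in C_c^\infty(0,1)$ with disjoint supports. The flow of $y$ then equals $\Phi_l$ at some time $t_l\in(0,1)$. We have $\dd y=\dd f$ and $y\cdot\nabla y=\nabla|y|^2/2+\iota_y\dd y$. So the Euler equation holds with $\xi^*=\partial_tf+\iota_y\dd f$ and a smooth $p^*$.

Choose $\vartheta_0\in C_c^\infty(0,1)$ with $\vartheta_0\ge0$ and $\vartheta_0(t_l)>0$ for all $l$, and solve
\[
\partial_ta+y\cdot\nabla a=\vartheta_0(t)\chi(x),\qquad a(0,\cdot)=0 .
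\]
Integration along particle paths shows that $a_0:=\min_\D a(1,\cdot)>0$. Set $\kappa=\varphi(a)$, where $\varphi$ is smooth, $\varphi(0)=1$, and $\varphi=0$ on $[a_0,\infty)$. Then $\sigma=\varphi'(a)\vartheta_0\chi$.
\end{proof}

We fix these profiles, and extend $y$, $p^*$, $\xi^*$, and $\sigma$ to $I=[0,2]$ with period $1$. In the rest of Section~\ref{sec:local}, constants $C$ depend only on $\D$, $\omega$, the space $E^m$, and these profiles.

\subsection{Local exact controllability (conclusion of Theorem~\ref{thm:local})}\label{sec:conclusion}

\subsubsection{Auxiliary problems}

We look for $(u,B)=(y+v,b)$ with a small pair $w=(v,b)$. Set
\[
X^k=E^k_*\times E^k_*,\qquad X^k_0=\{(v,b)\in X^k:\ \sH b=0\}.
\]
For $\varepsilon\in(0,1]$, the frozen coefficients $\wt w=(\wt v,\wt b)$ range over
\[
\mathcal B_\varepsilon=\{\wt w\in\E^m(I):\ \wt w(t)\in X^m\text{ for all }t,\ \|\wt w\|_{m,I}\le\varepsilon\}.
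\]
Multiplication by $\kappa$ does not preserve $X^m$, so we define our operators on arbitrary pairs of vector fields:
\begin{align*}
R_0w&=\big(\sP((\nabla y)^\top\sP v)-\sG(\sP v\cdot\nabla y),\ -\sP b\cdot\nabla y\big),\\
Mw&=\big(\wt v\cdot\nabla v-\wt b\cdot\nabla b,\ \wt v\cdot\nabla b-\wt b\cdot\nabla v\big),\\
R_1w&=-\big(\sG(\wt v\cdot\nabla\sP v-\wt b\cdot\nabla\sP b),\ (\sG+\sH)(\wt v\cdot\nabla\sP b-\wt b\cdot\nabla\sP v)\big),
\end{align*}
where $\sP v\cdot\nabla y$ means $(\sP v)\cdot\nabla y$. We put
\[
L_0=\partial_t+y\cdot\nabla+R_0,\qquad N=M+R_1,\qquad L=L_0+N .
\]
If $w$ takes values in $X^m$, then $\sG(v\cdot\nabla y)=\sG(y\cdot\nabla v)$ by Lemma~\ref{lem:calculus}(a). In that case,
\begin{equation}\label{eq:constrained}
\begin{aligned}
L_0w&=\big(\partial_tv+\sP\Lie_yv,\ \partial_tb+[y,b]\big),\\
Nw&=\big(\sP(\wt v\cdot\nabla v-\wt b\cdot\nabla b),\ \sP_0(\wt v\cdot\nabla b-\wt b\cdot\nabla v)\big).
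\end{aligned}
\end{equation}
The projection $\sP_0$ makes the frozen system conserve $\sH b$. It has no effect when $\wt w=w$.

By Lemma~\ref{lem:calculus}(b), and since $\sH$ maps $L^2$ boundedly into $E^m$, the operator $R_1$ has norm at most $C\varepsilon$ on $E^m$. The commutator $[M,\kappa]$ only multiplies by $\wt v\cdot\nabla\kappa$ and $\wt b\cdot\nabla\kappa$. The operator $R_0$ is composed of $\sP$, $\sG$, and smooth multipliers. It is therefore bounded on $E^m$ and on $E^{m+1}$, and Lemma~\ref{lem:calculus}(c) applies to its commutator with $\kappa$. Altogether, at each time,
\begin{equation}\label{eq:ops}
\|Nw\|_m\le C\varepsilon\|w\|_{m+1},\quad
\|[N,\kappa]w\|_m\le C\varepsilon\|w\|_m,\quad
\|[R_0,\kappa]w\|_{m+1}\le C\|w\|_m .
\end{equation}

\begin{theorem}[cf.\ Section~\ref{sec:wp}]\label{thm:wp}
Let $\wt w\in\mathcal B_\varepsilon$ and $s\in I$, and let $\zeta\in E^m$ and $F\in\E^m(I)$ be pairs of vector fields.
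\begin{enumerate}
\item[(a)] The problem $Lw=F$, $w(s)=\zeta$, has a unique solution $w\in\E^m(I)$, and
\[
\|w\|_{m,I}+\|\partial_tw\|_{C^0(I\times\D)}\le C(\|\zeta\|_m+\|F\|_{m,I}).
\]
\item[(b)] If $\zeta$ and all $F(t)=(F_1,F_2)(t)$ lie in $X^m$, then $w(t)=(v,b)(t)\in X^m$ for all $t$, and $\partial_t\sH b=\sH F_2$.
\item[(c)] The map $(\wt w,\zeta,F)\mapsto w$ respects $\rightsquigarrow$.
\end{enumerate}
The same holds on subintervals of $I$, and also for $L_0$ with $m+1$ in place of $m$.
\end{theorem}

\begin{theorem}[cf.\ Section~\ref{sec:damping}]\label{thm:damping}
To each $\wt w\in\mathcal B_\varepsilon$ and $\zeta\in X^m_0$ one can assign controls $\xi',\eta'\in\E^m(I)$, supported in $\supp\sigma$ and with $\sP_0\eta'=\eta'$, such that the solution of
\[
Lw=(\sP\xi',\eta'),\qquad w(0)=\zeta
\]
takes values in $X^m_0$ and satisfies
\begin{equation}\label{eq:damping}
\|w\|_{m,I}\le C\|\zeta\|_m,\qquad \|w(2)\|_m\le C\varepsilon\|\zeta\|_m .
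\end{equation}
The map $(\wt w,\zeta)\mapsto w$ respects $\rightsquigarrow$.
\end{theorem}

\subsubsection{Completing the proof of Theorem~\ref{thm:local}}

Write $\zeta_0=(u_0,B_0)$ and $\zeta_T=(u_T,B_T)$.

\paragraph{Step 1. Adjusting the fluxes that are not conserved.}
Let $Z_\omega$ be the image under $\sH$ of the smooth divergence-free fields with compact support in $\omega\setminus\partial\D$. If $Q\in Z(\D)$ is orthogonal to $Z_\omega$, then $Q$ is a gradient in $\omega\setminus\partial\D$ by de Rham's theorem. It is then a gradient in $\omega$, because loops in $\omega$ can be pushed off the boundary. Therefore \eqref{eq:flux} implies $\sH(B_T-B_0)\in Z_\omega$. Since $Z_\omega$ has finite dimension, there is a smooth divergence-free $\overline\eta$, compactly supported in $\omega\setminus\partial\D$, with
\[
\sH\overline\eta=\sH(B_T-B_0),\qquad \|\overline\eta\|_m\le C\delta .
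\]
Fix $\vartheta\in C_c^\infty(0,2)$ with integral $1$.

\paragraph{Step 2. Fixed point.}
Let $\wt w\in\mathcal B_\varepsilon$, and let $\zeta\in X^m_0$ satisfy $\|\zeta\|_m\le\mu$. Take $w$ from Theorem~\ref{thm:damping}, and solve backwards in time
\[
L\widehat w=(0,\vartheta\overline\eta),\qquad \widehat w(2)=\zeta_T-w(2).
\]
Define
\[
\mathcal F(\wt w,\zeta)=\big(w+\widehat w,\ \zeta_0-\widehat w(0)\big).
\]
By Theorem~\ref{thm:wp}(b), the magnetic component of $\widehat w(0)$ has harmonic part $\sH B_T-\sH\overline\eta=\sH B_0$. Hence $\zeta_0-\widehat w(0)\in X^m_0$. There is $C_1\ge1$, independent of $\varepsilon$, $\mu$, and $\delta$, such that
\[
\|w\|_{m,I}\le C_1\mu,\qquad \|\widehat w\|_{m,I}\le C_1(\delta+\varepsilon\mu).
\]
We choose
\[
\varepsilon=\frac1{2C_1},\qquad \mu=\frac{\varepsilon}{C_1+1},\qquad \delta=\frac{\mu}{2(C_1+1)} .
\]
Then $\|\zeta_0-\widehat w(0)\|_m\le\mu$ and $\|w+\widehat w\|_{m,I}\le\varepsilon$. So $\mathcal F$ maps the set
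\[
\mathcal B_\varepsilon\times\{\zeta\in X^m_0:\ \|\zeta\|_m\le\mu\}
\]
into itself. For the uniform norm, this set is closed and convex, and $\mathcal F$ is continuous by Theorems~\ref{thm:wp}(c) and~\ref{thm:damping}. Its image is relatively compact by Theorem~\ref{thm:wp}(a) and the Arzel\`a--Ascoli theorem. Schauder's theorem gives a fixed point $(\wt w,\zeta)$.

\paragraph{Step 3. Return to MHD.}
At the fixed point, write $(v,b)=\wt w=w+\widehat w$. This pair equals $\zeta+\widehat w(0)=\zeta_0$ at $t=0$, and it equals $\zeta_T$ at $t=2$. By \eqref{eq:constrained} and $\sP_0[v,b]=[v,b]$,
\[
\partial_tv+\sP(\Lie_yv+v\cdot\nabla v-b\cdot\nabla b)=\sP\xi',\qquad
\partial_tb+[y+v,b]=\eta'+\vartheta\overline\eta .
\]
By \eqref{eq:lie}, $y\cdot\nabla v+v\cdot\nabla y=\Lie_yv+\iota_v\dd y$. Consequently, \eqref{eq:mhd} is solved by
\begin{gather*}
u=y+v,\qquad B=b,\qquad \xi=\xi^*+\xi'+\iota_v\dd y,\qquad \eta=\eta'+\vartheta\overline\eta,\\
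\nabla p=\sG(\xi-u\cdot\nabla u+B\cdot\nabla B).
\end{gather*}
All these fields belong to $\E^m(I)$; for $\nabla p$ this follows from Lemma~\ref{lem:calculus}(b). The controls have compact support in $(0,2)\times\omega$, and $y$ vanishes at $t=0$ and $t=2$. This proves Theorem~\ref{thm:local}. \qed

\subsection{Proof of Theorem~\ref{thm:wp}}\label{sec:wp}

(a) On the Elsasser variables $v\pm b$, the operator $\partial_t+y\cdot\nabla+M$ acts as
\[
\partial_t+(y+\wt v\mp\wt b)\cdot\nabla .
\]
Both drifts are tangential and bounded in $\E^m(I)$, uniformly for $\varepsilon\le1$. The remaining part $R_0+R_1$ preserves $\E^m(I)$ and is bounded on $E^m$, uniformly in $t$ and $\wt w$. Existence, uniqueness, and the bound for $w$ follow from (F3) by Picard iteration and Gr\"onwall's inequality. The equation then bounds $\partial_tw$. For $L_0$ the same argument works in $E^{m+1}$, since $y$ is smooth.

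(b) Split $w=w_1+w_2$ with $w_1=(\sP v,\sP b)$ and $w_2=(\sG v,\sG b)$. By \eqref{eq:constrained} and Lemma~\ref{lem:calculus}(a), $Lw_1$ is orthogonal to $w_2$. So is $F$. Moreover, $R_0w_2=R_1w_2=0$, and $y\cdot\nabla+M$ is skew-symmetric in $L^2$. Hence
\[
0=\langle Lw_2,w_2\rangle=\frac12\frac{\dd}{\dd t}\|w_2\|_{L^2}^2 .
\]
Since $w_2(s)=0$, we get $w_2=0$. Applying $\sH$ to the second components in \eqref{eq:constrained} gives $\partial_t\sH b=\sH F_2$.

(c) Let the data converge in the sense of $\rightsquigarrow$. By (a) and the Arzel\`a--Ascoli theorem, every subsequence of the solutions has a further subsequence that converges in this sense, hence in $C^0(I;C^1)$. All terms of the time-integrated equation then converge in $L^2$. So the limit solves the limiting problem, and uniqueness identifies it. \qed

\subsection{Proof of Theorem~\ref{thm:damping}}\label{sec:damping}

\subsubsection{The decoupled system}

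For $L_0$ there is an explicit null control, obtained by cutting off transported potentials.

\begin{lemma}\label{lem:decoupled}
For $\zeta'\in X^{m+1}_0$ there are $w',\xi',\eta'\in\E^{m+1}([0,1])$ such that
\[
L_0w'=(\sP\xi',\eta'),\qquad w'(0)=\zeta',\qquad w'(1)=0 .
\]
The controls are supported in $\supp\sigma$, and $\sP_0\eta'=\eta'$. The map $\zeta'\mapsto(w',\xi',\eta')$ is linear and bounded, and it respects $\rightsquigarrow$.
\end{lemma}

\begin{proof}
Write $\zeta'=(v',b')$. Transport a $1$-form $W$ and a $(d-2)$-form $A$ by the smooth flow of $y$:
\[
\partial_tW+\Lie_yW=0,\quad W(0)=v',\qquad\quad \partial_tA+\Lie_yA=0,\quad A(0)=\sA b'.
\]
Then $W\in\E^{m+1}$ and $A\in\E^{m+2}$. The form $A$ stays normal, because the flow preserves $\partial\D$. Set
\[
w'=\big(\sP(\kappa W),\ \curl(\kappa A)\big),\qquad \xi'=\sigma W,\qquad \eta'=\curl(\sigma A).
\]
We have $w'(1)=0$. Also $w'(0)=\zeta'$, because $\sH b'=0$ gives $\curl\sA b'=b'$. Furthermore,
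\[
(\partial_t+\Lie_y)(\kappa W)=\sigma W,\qquad (\partial_t+\Lie_y)(\kappa A)=\sigma A .
\]
Apply $\sP$ to the first identity, noting that $\Lie_y$ maps gradients to gradients. Apply $\curl$ to the second, using \eqref{eq:cartan}. In view of \eqref{eq:constrained}, this gives the equation. The other claims follow from (F1) and Lemma~\ref{lem:calculus}(a).
\end{proof}

\subsubsection{The two stages}

\paragraph{Stage 1. Gaining a derivative on $[0,1]$.}
Let $g=(g_1,g_2)$ be the free solution, $Lg=0$ with $g(0)=\zeta$. By Theorem~\ref{thm:wp}, $g$ takes values in $X^m_0$ and $\|g\|_{m,[0,1]}\le C\|\zeta\|_m$. In particular, $g_2=\curl\sA g_2$. On $[0,1]$ we use the controls
\[
\xi'=\sigma g_1,\qquad \eta'=\curl(\sigma\sA g_2).
\]
Their $\E^m$ norms are at most $C\|\zeta\|_m$. Let $w$ solve $Lw=(\sP\xi',\eta')$ with $w(0)=\zeta$.

We compare $w$ with $\kappa g$, which also starts at $\zeta$, vanishes at $t=1$, and satisfies
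\[
L(\kappa g)=\sigma g+[R_0,\kappa]g+[N,\kappa]g .
\]
Subtraction gives
\[
L(w-\kappa g)=F-[N,\kappa]g,\qquad
F:=\big([\sP,\sigma]g_1,\ [\curl,\sigma]\sA g_2\big)-[R_0,\kappa]g .
\]
By Lemma~\ref{lem:calculus}(c), (F1), and \eqref{eq:ops}, the source $F$ is one derivative smoother than $g$:
\[
\|F\|_{m+1,[0,1]}\le C\|\zeta\|_m .
\]
Let $e=(e_1,e_2)$ solve $L_0e=F$ with $e(0)=0$. Then $\|e\|_{m+1,[0,1]}\le C\|\zeta\|_m$, and
\[
L(w-\kappa g-e)=-[N,\kappa]g-Ne,\qquad (w-\kappa g-e)(0)=0 .
\]
By \eqref{eq:ops}, the right-hand side has $\E^m$ norm at most $C\varepsilon\|\zeta\|_m$. Since $\kappa(1)=0$, Theorem~\ref{thm:wp}(a) yields $\|w(1)-e(1)\|_m\le C\varepsilon\|\zeta\|_m$. The projection $(\sP,\sP_0)$ fixes $w(1)\in X^m_0$. Hence $\zeta':=(\sP e_1(1),\sP_0e_2(1))\in X^{m+1}_0$ satisfies
\begin{equation}\label{eq:stage1}
\|w(1)-\zeta'\|_m\le C\varepsilon\|\zeta\|_m,\qquad \|\zeta'\|_{m+1}\le C\|\zeta\|_m .
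\end{equation}

\paragraph{Stage 2. Removing the smoother part on $[1,2]$.}
Apply Lemma~\ref{lem:decoupled} to $\zeta'$, shifted to $[1,2]$ by periodicity. We continue $w$ by solving $Lw=(\sP\xi',\eta')$ with the controls from that lemma. Then $L(w-w')=-Nw'$, and \eqref{eq:ops} and \eqref{eq:stage1} give
\[
\|Nw'\|_{m,[1,2]}\le C\varepsilon\|\zeta'\|_{m+1}\le C\varepsilon\|\zeta\|_m .
\]
Since $w'(2)=0$,
\[
\|w(2)\|_m\le C\big(\|w(1)-\zeta'\|_m+\|Nw'\|_{m,[1,2]}\big)\le C\varepsilon\|\zeta\|_m .
\]

The controls of both stages vanish near $t=1$. Together they belong to $\E^m(I)$, with norm at most $C\|\zeta\|_m$. This gives the first bound in \eqref{eq:damping}, and $w$ takes values in $X^m_0$ by Theorem~\ref{thm:wp}(b). Finally, $g$, $F$, $e$, $\zeta'$, the controls, and $w$ are obtained successively from $(\wt w,\zeta)$ by operations that respect $\rightsquigarrow$. \qed

\section{From interior to boundary controls}\label{sec:boundary}

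We now prove Theorem~\ref{thm:boundary}. Let $(u,B)$ solve \eqref{eq:mhdb}, and let $Q$ be a test field as in that theorem. By \eqref{eq:cartan} and the computation \eqref{eq:stokes},
\begin{equation}\label{eq:consb}
\frac{\dd}{\dd t}\int_\Omega B\cdot Q\,\dd x=\int_{\partial\Omega}Q\wedge\iota_u\iota_B\vol=0 .
\end{equation}
Indeed, the pullback of $Q$ vanishes on $\Gc$, and that of $\iota_u\iota_B\vol$ vanishes on $\Gw$. So \eqref{eq:fluxb} is necessary.

For sufficiency we use higher-order reflections \cite{Hestenes}, which are applied to stream functions in \cite{KNV,R}. Let $a_1,\dots,a_{m+2}$ solve the Vandermonde system
\[
\sum_ja_j(-1/j)^k=1,\qquad k=0,\dots,m+1 .
\]
Suppose that a form $\beta$ of class $E^m$ is given on one side of a hypersurface $\{\rho=0\}$. Suppose also that maps $\Psi_j$ send the other side to this one, with $\Psi_j(x',\rho)=(x',-\rho/j)$ in collar coordinates. Then
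\begin{equation}\label{eq:reflect}
\sum_ja_j\Psi_j^*\beta
\end{equation}
extends $\beta$ across the hypersurface in the class $E^m$. The equation with $k=m+1$ is needed for the components that contain $\dd\rho$. The extension is closed if $\beta$ is closed. Applied to $\beta=\iota_f\vol$, it therefore extends divergence-free fields $f$ to divergence-free fields.

\subsection{Transversal walls: case (A)}

Glue $\overline\Omega$ to a mirror copy of itself along $\Gc$, using a collar of $\Gc$ generated by a vector field tangent to $\Gw$. The result is a compact, connected, oriented, smooth manifold $\D$, whose boundary is the double of $\Gw$. Extend the Euclidean metric from $\overline\Omega$ to a smooth metric on $\D$, and set $\omega=\D\setminus\overline\Omega$. A component of $\partial\D$ that misses $\omega$ would be a component of $\partial\Omega$ that misses $\Gc$. So $\omega$ meets every component of $\partial\D$.

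Composing the mirror map with a reparametrization of the collar, we obtain orientation-reversing diffeomorphisms $\Psi_j\colon\overline\omega\to\overline\Omega$ of the above form. They fix $\Gc$ pointwise and map $\overline\omega\cap\partial\D$ onto $\Gw$. Hence \eqref{eq:reflect} extends each admissible field $f$ to a field $\overline f\in E^m_*$ on $\D$. For $Q\in Z(\D)$, a change of variables gives
\[
\langle\overline f,Q\rangle=\int_\D Q\wedge\iota_{\overline f}\vol=\int_\Omega f\cdot Q'\,\dd x,\qquad
Q':=Q-\sum_ja_j(\Psi_j^{-1})^*Q .
\]
The form $Q'$ is smooth and closed on $\overline\Omega$. Its pullback to $\Gc$ vanishes, since $\sum_ja_j=1$. Thus \eqref{eq:fluxb} implies that $\overline B_T-\overline B_0$ is orthogonal to $Z(\D)$. Theorem~\ref{thm:interior} joins the extended states, and the restriction of that trajectory to $\Omega$ solves \eqref{eq:mhdb}.

\subsection{Smooth boundaries: case (B)}

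If $\Gc\cap\Gw=\emptyset$, we are in case (A). Otherwise we first let the domain bulge out through $\Gc$ for a short time, which will reduce the problem to case (A).

Let $r(x')\in[0,\infty]$ be the distance from $x'\in\partial\Omega$ to $\Gw$, measured within $\partial\Omega$. Choose $r_0>0$ so small that $\Gc\cap\{r\le6r_0\}$ is a smooth collar of $\partial\Gc$ with coordinate $r$, and that all four given fields are tangential where $r\le6r_0$. Let $h$ be a smooth function of $r$ with
\[
h=0\ \text{ for }r\le r_0,\qquad \dd h/\dd r>0\ \text{ for }r_0<r<2r_0,\qquad h=1\ \text{ for }r\ge2r_0 .
\]
Near $\partial\Omega$ we use coordinates $(x',s)$, where $s\in(-3s_1,3s_1)$ is the signed distance to $\partial\Omega$, positive outside. Fix a smooth $\theta\colon[0,1]\to[0,1]$ that equals $0$ near $0$ and $1$ near $1$. For small $\tau>0$ and $t\in[0,\tau]$, set
\[
\rho(t,x)=s-\tau^2\theta(t/\tau)h(x'),\qquad \Omega_t=\Omega\cup\{\rho(t,\cdot)<0\}.
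\]
The functions $\rho$, $\partial_t\rho$, and $\partial_t^2\rho$ are bounded in every spatial $C^k$ norm, uniformly in $\tau$.

\begin{lemma}\label{lem:inflate}
For every sufficiently small $\tau$, there is a divergence-free solution of the unforced MHD equations in $\Omega_t$, $0\le t\le\tau$, with initial state $(u_0,B_0)$ and with the following properties. The fields $u$, $B$, $\nabla p$ are restrictions of fields in $\E^m([0,\tau])$, and
\begin{equation}\label{eq:material}
\partial_t\rho+(u\pm B)\cdot\nabla\rho=0\qquad\text{on }\partial\Omega_t\cap\{r\le3r_0\}.
\end{equation}
\end{lemma}

\begin{proof}
Let $V=\Omega\cup\{|s|<s_1\}$, regarded as a subset of a large flat torus $\mathbb T$, and assume $\tau^2<s_1/2$. Applying \eqref{eq:reflect} in the coordinates $(x',\rho)$ and cutting off for $s\ge2s_1$, we obtain extension operators $\mathsf E_t$ from $\Omega_t$ to $\mathbb T$. They are uniformly bounded in $L^2$ and in $E^m$. They send divergence-free fields to fields that are divergence-free in $V$.

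\emph{Step 1. The pressure.}
Fix a smooth $\gamma\ge0$ on $\partial\Omega$, not identically zero and supported in $\{r\ge5r_0\}$. For fields $z^\pm\in E^m$ on $\mathbb T$, put
\[
F=-\operatorname{tr}(\nabla z^+\nabla z^-),\qquad
K=\partial_t^2\rho+(z^++z^-)\cdot\nabla\partial_t\rho+\nabla^2\rho\,(z^+,z^-).
\]
Let $p$ solve the Neumann problem
\[
\Delta p=F\ \text{ in }\Omega_t,\qquad \nabla p\cdot\nabla\rho=K+c\gamma\ \text{ on }\partial\Omega_t,
\]
where the number $c=c(t)$ is determined by the compatibility condition. Let $p_1$ solve $\Delta p_1=F-\gamma_1\int_{\mathbb T}F$ on $\mathbb T$, where $\gamma_1$ is a fixed smooth function with integral $1$ that vanishes in $V$. Since $p-p_1$ is harmonic in $\Omega_t$, the field
\[
\Pi[z]=\nabla p_1+\mathsf E_t\nabla(p-p_1)
\]
satisfies
\[
\Pi[z]=\nabla p\ \text{ in }\Omega_t,\qquad \dv\Pi[z]=F\ \text{ in }V .
\]
The sets $\Omega_t$ are images of $\Omega$ under diffeomorphisms that depend smoothly on $t$ and tend to the identity in $C^\infty$ as $\tau\to0$. So (F2) gives $\|\Pi[z]\|_m\le C(1+\|z\|_m)^2$, uniformly in $t$ and in small $\tau$. By the energy estimate for the Neumann problem, $\Pi[z]\in L^2$ depends continuously on $t$ and on $z\in C^1$. Thus $\Pi$ preserves $\E^m([0,\tau])$ and respects $\rightsquigarrow$.

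\emph{Step 2. Existence.}
Given $\wt z$ in the closed ball of radius $\Lambda$ in $\E^m([0,\tau])$, solve on $\mathbb T$
\[
\partial_tz^\pm+\wt z^\mp\cdot\nabla z^\pm=-\Pi[\wt z],\qquad z^\pm(0)=\mathsf E_0(u_0\pm B_0).
\]
If $\tau\Lambda\le1$, then (F3) gives $\|z\|_{m,[0,\tau]}\le C\big(\|z(0)\|_m+\tau(1+\Lambda)^2\big)$. For a large fixed $\Lambda$ and all small $\tau$, the ball is therefore mapped into itself. Continuity and compactness for the uniform norm follow as in Section~\ref{sec:wp}. Schauder's theorem gives a fixed point $z$.

The continuous functions $\dv z^\pm$ satisfy, in the sense of distributions,
\[
(\partial_t+z^\mp\cdot\nabla)\dv z^\pm=F-\dv\Pi[z]=0\quad\text{in }V,
\]
and they vanish in $V$ at $t=0$. Since the drifts are $C^1$, these functions are constant along the characteristics in $V$. For small $\tau$, the backward characteristics issuing from $\Omega_t$ stay in $V$. Hence $\dv z^\pm=0$ in $\Omega_t$. It follows that $u=(z^++z^-)/2$, $B=(z^+-z^-)/2$, and $p$ solve the MHD equations there.

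\emph{Step 3. The wall condition.}
Let $\nu^\pm=\partial_t\rho+z^\pm\cdot\nabla\rho$. These functions are $C^1$ in time and space, and on $\partial\Omega_t$
\[
(\partial_t+z^\mp\cdot\nabla)\nu^\pm=K-\nabla p\cdot\nabla\rho=-c\gamma .
\]
Since $\partial_s\rho=1$, the fields $Y^\mp=\partial_t+z^\mp\cdot\nabla-\nu^\mp\partial_s$ are tangent to $\{\rho=0\}$. On this hypersurface,
\begin{equation}\label{eq:nu}
Y^\mp\nu^\pm=-\nu^\mp\partial_s\nu^\pm\qquad\text{where }r<5r_0 .
\end{equation}
Along the integral curves of $Y^\mp$, the function $r$ changes at a speed at most $C'$, with $C'$ independent of $\tau$. Let $\overline\nu(t)$ be the maximum of $|\nu^+|+|\nu^-|$ on $\partial\Omega_t\cap\{r\le4r_0-C't\}$. We have $\overline\nu(0)=0$, and integral curves followed backwards in time stay in these sets. Integrating \eqref{eq:nu} gives $\overline\nu(t)\le C\int_0^t\overline\nu(t')\,\dd t'$, so $\overline\nu=0$. For $\tau\le r_0/C'$, this proves \eqref{eq:material}.
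\end{proof}

\paragraph{Conclusion.}
Apply Lemma~\ref{lem:inflate} to $(u_0,B_0)$ and to $(-u_T,-B_T)$, with the same $\tau<T/2$. Transform the second solution by the symmetry $(u,B,p)(t)\mapsto(-u,-B,p)(T-t)$. Since $h=0$ near $\Gw$, condition \eqref{eq:material} shows that we obtain solutions of \eqref{eq:mhdb} on $[0,\tau]$ and on $[T-\tau,T]$. Their states at the times $\tau$ and $T-\tau$ are defined in $\Omega_\tau$. They are tangential on $\partial\Omega_\tau\cap\{r\le3r_0\}$, because $\partial_t\rho(\tau,\cdot)=0$.

Now cut off the top of the bulge:
\begin{gather*}
\Omega^\sharp=\Omega_\tau\setminus\{s\ge\tau^2/2\},\\
\Gc^\sharp=\{s=\tau^2/2,\ h\ge1/2\},\qquad \Gw^\sharp=\{s=\tau^2h,\ h\le1/2\}.
\end{gather*}
Since $1/2$ is a regular value of $h$, this configuration satisfies Assumption~\ref{ass}(A). The two states are admissible for it.

It remains to check \eqref{eq:fluxb} in $\Omega^\sharp$. Let $Q$ be a test field for $(\Omega^\sharp,\Gc^\sharp)$. Enlarge $\Gc$ by a small open collar to a set $G\subset\partial\Omega$, and let
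\[
O=\{(x',s)\in\overline{\Omega^\sharp}:\ x'\in G,\ s>-s_1\}.
\]
The set $\Gc^\sharp$ is a deformation retract of $O$. Hence $Q=\nabla q$ in $O$, with $q=0$ on $\Gc^\sharp$. Choose a smooth $\chi$, compactly supported in $O$ and equal to $1$ near the points of $O$ with $x'\in\Gc$ and $s\ge0$. The field $Q'=Q-\nabla(\chi q)$ is curl-free and vanishes on $\Gc$ and in $\Omega^\sharp\setminus\Omega$. So it is a test field for $(\Omega,\Gc)$. Admissible fields in $\Omega^\sharp$ are orthogonal to $\nabla(\chi q)$. Using \eqref{eq:consb}, we find
\[
\int_{\Omega^\sharp}\big(B(T-\tau)-B(\tau)\big)\cdot Q\,\dd x
=\int_\Omega\big(B(T-\tau)-B(\tau)\big)\cdot Q'\,\dd x
=\int_\Omega(B_T-B_0)\cdot Q'\,\dd x=0 .
\]
By case (A), the two states are joined in $\Omega^\sharp$ during $[\tau,T-\tau]$. As $\Gw\subset\Gw^\sharp$, the restrictions to $\Omega$ of the three pieces form the required solution of \eqref{eq:mhdb}. This proves Theorem~\ref{thm:boundary}. \qed

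\begin{thebibliography}{99}
\small

\bibitem{ADN} S.~Agmon, A.~Douglis, and L.~Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions I, \emph{Comm. Pure Appl. Math.} 12 (1959), 623--727.

\bibitem{Aronszajn} N.~Aronszajn, A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order, \emph{J. Math. Pures Appl.} 36 (1957), 235--249.

\bibitem{BF} C.~Bardos and U.~Frisch, Finite-time regularity for bounded and unbounded ideal incompressible fluids using H\"older estimates, in \emph{Turbulence and Navier--Stokes Equations}, Lecture Notes in Math. 565, Springer, 1976, 1--13.

\bibitem{BLR} C.~Bardos, G.~Lebeau, and J.~Rauch, Sharp sufficient conditions for the observation, control, and stabilization of waves from the boundary, \emph{SIAM J. Control Optim.} 30 (1992), 1024--1065.

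\bibitem{BB} J.-P.~Bourguignon and H.~Brezis, Remarks on the Euler equation, \emph{J. Funct. Anal.} 15 (1974), 341--363.

\bibitem{Coron} J.-M.~Coron, On the controllability of 2-D incompressible perfect fluids, \emph{J. Math. Pures Appl.} 75 (1996), 155--188.

\bibitem{CMS} J.-M.~Coron, F.~Marbach, and F.~Sueur, Small-time global exact controllability of the Navier--Stokes equation with Navier slip-with-friction boundary conditions, \emph{J. Eur. Math. Soc.} 22 (2020), 1625--1673.

\bibitem{CDK} G.~Csat\'o, B.~Dacorogna, and O.~Kneuss, \emph{The Pullback Equation for Differential Forms}, Birkh\"auser, 2012.

\bibitem{DRX} N.~De Nitti, M.~Rissel, and Z.~Xu, Controllability of incompressible MHD via degenerate magnetic forcing, arXiv:2612.26130.

\bibitem{Glass} O.~Glass, Exact boundary controllability of 3-D Euler equation, \emph{ESAIM Control Optim. Calc. Var.} 5 (2000), 1--44.

\bibitem{Hestenes} M.~R.~Hestenes, Extension of the range of a differentiable function, \emph{Duke Math. J.} 8 (1941), 183--192.

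\bibitem{KNV} I.~Kukavica, M.~Novack, and V.~Vicol, Exact boundary controllability for the ideal magneto-hydrodynamic equations, \emph{J. Differential Equations} 318 (2022), 94--112.

\bibitem{KO} I.~Kukavica and W.~S.~O\.za\'nski, Exact boundary controllability of the 3D incompressible ideal MHD system, arXiv:2410.02588.

\bibitem{Kuzmin} G.~A.~Kuz'min, Ideal incompressible hydrodynamics in terms of the vortex momentum density, \emph{Phys. Lett. A} 96 (1983), 88--90.

\bibitem{Morrey} C.~B.~Morrey, \emph{Multiple Integrals in the Calculus of Variations}, Springer, 1966.

\bibitem{Oseledets} V.~I.~Oseledets, On a new way of writing the Navier--Stokes equation. The Hamiltonian formalism, \emph{Russian Math. Surveys} 44 (1989), 210--211.

\bibitem{R} M.~Rissel, Exact controllability of incompressible ideal magnetohydrodynamics in two dimensions, \emph{Pure Appl. Anal.} 7 (2025), 661--700. Statement numbers refer to arXiv:2306.03712.

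\bibitem{RW} M.~Rissel and Y.-G.~Wang, Global exact controllability of ideal incompressible magnetohydrodynamic flows through a planar duct, \emph{ESAIM Control Optim. Calc. Var.} 27 (2021), Paper No.~103.

\bibitem{Russell} D.~L.~Russell, Controllability and stabilizability theory for linear partial differential equations: recent progress and open questions, \emph{SIAM Rev.} 20 (1978), 639--739.

\bibitem{Schwarz} G.~Schwarz, \emph{Hodge Decomposition: A Method for Solving Boundary Value Problems}, Lecture Notes in Math. 1607, Springer, 1995.

\bibitem{Zhang} X.~Zhang, Remarks on the controllability of some quasilinear equations, arXiv:0904.2427.

\end{thebibliography}
\end{document}
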